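# Deterministic Black-Box Identity Testing of Read-$k$ Oblivious Algebraic Branching Programs in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper concerns algebraic branching programs (ABPs) that may read each variable several times. An *oblivious* ABP of width $w$ and degree $d$ is a product of $w\times w$ matrices, each of which has as its entries polynomials of degree at most $d$ in one variable. The program has *read $k$* if no variable is used by more than $k$ of the matrices. The reads may occur in any order.

The main result is an explicit hitting set of size
$$\exp\big((\log 2kn)^{O(k)}\cdot\log^3 w\cdot\log^2 d\big)$$
for all such programs in $n$ variables. It does not depend on the order of the reads, and it works over every field, with points taken from an extension if the field is small. For each fixed $k$, this gives a deterministic black-box identity test in quasi-polynomial time. The best previous test, by Anderson, Forbes, Saptharishi, Shpilka and Volk, takes time $(nwd)^{\tilde O(n^{1-1/2^{k-1}})}$ for fixed $k$ and must be given the order. Our result answers their questions about improving this running time and removing the dependence on the order.

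The hitting set comes from a sum of logarithmically many monomial maps. We show that each summand halves the order of vanishing of the polynomial, by bounding the Gaussian width of a Newton polytope. The test also applies to non-oblivious ABPs in which each variable labels at most $k$ edges, and to limits of read-$k$ oblivious ABPs.

## 1 Introduction

Polynomial identity testing (PIT) asks whether a given algebraic computation produces the zero polynomial. Evaluation at a random point solves the problem efficiently [1, 2]. A deterministic *black-box* test must instead use a *hitting set*: a fixed set of points that contains a non-root of every nonzero polynomial in the class at hand.

Efficient deterministic tests for general circuits would imply circuit lower bounds [3, 4, 5]. Much work has therefore gone into restricted models for which lower bounds are already available. A central example is the read-once oblivious ABP (ROABP), whose width is characterized by Nisan's rank method [6]. Raz and Shpilka [7] gave a polynomial-time white-box test for this model. Forbes and Shpilka [8] constructed quasi-polynomial hitting sets for a known variable order, and later work handled unknown orders and improved the parameters [9, 10, 11].

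Much less has been known once a variable may be read twice. Anderson, Forbes, Saptharishi, Shpilka and Volk [12] proved a width lower bound of $\exp(n/k^{O(k)})$ for read-$k$ oblivious ABPs. For identity testing they obtained a hitting set of size
$$(nwd)^{\tilde O(n^{1-1/2^{k-1}})\cdot\exp(k^2)},$$
whose construction uses the order of the reads. They asked for a faster test, and for a test that works without this order. To our knowledge, their bound has remained the best published one, even for $k=2$ and with white-box access.

We resolve both questions with a quasi-polynomial hitting set for every constant $k$ (Theorem 3). The width and the degree may be polynomial, or even quasi-polynomial, in $n$. No multilinearity or restriction on the characteristic is required. For polynomial width and degree, the size remains $2^{n^{o(1)}}$ whenever $k=o(\log n/\log\log n)$.

Quasi-polynomial black-box tests were previously published for several subclasses:

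- programs that make $k$ passes in the same order [12];
- sums of a constant number of ROABPs [13];
- sums of a constant number of ABPs in which each variable labels one edge [14];
- multilinear read-$k$ formulas [15];
- read-4 formulas in characteristic zero or at least five [16].

The full model is exponentially stronger than sums of constantly many ROABPs, already for $k=2$ [12]. Our theorem covers all these subclasses, although it does not improve their specialized bounds. The recent polynomial-size hitting sets for noncommutative ABPs [17, 18] substitute matrices for the variables and address a different problem.

### 1.1 Techniques

Our generator is a sum of independent copies of one monomial map $G$. Its $i$th coordinate is the product of the seed variables in the $i$th set of a Nisan–Wigderson design [19]. We prove that if $f$ vanishes to order $m$ at the origin, then it vanishes to order at most $m/2$ at the generic point of $G$. The model is closed under shifts, so logarithmically many copies reduce the order to zero. The use of shifts to create small monomials goes back to [20, 9]. Selecting monomials or faces by successive weight functions is familiar from [10, 21].

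The halving statement reduces to a question about polytopes. Let $v_1,\dots,v_n$ be the normalized incidence vectors of the design, which are nearly orthogonal. We pass to an initial form $g$ of $f$, of degree $m$, whose exponent vectors $\alpha$ all give the same value of $\sum_i\alpha_iv_i$. It suffices to show that the Newton polytope of $g$ has Gaussian width at most $m/6$.

To see why this should hold, give the variables random weights $\omega$, and let $X$ be the heaviest exponent vector. Write $\Sigma_{ij}$ for the average response of $X_i$ to a change in $\omega_j$. The Gaussian width is essentially a multiple of the trace of $\Sigma$. Since $\sum_iX_iv_i$ is constant,
$$\operatorname{tr}\Sigma=-\sum_{i\ne j}\Sigma_{ij}\langle v_i,v_j\rangle .$$

We partition the off-diagonal positions into rectangles $A\times B$, using each variable only polylogarithmically often. For each rectangle, a few cuts of the program separate the reads of $A$ from those of $B$. Cuts of this kind underlie the lower bounds in [22, 23, 12]. Here they imply that, as the weights on $A$ vary, the coordinates of $X$ in $B$ run through a short list. If those coordinates are spread out, then $\sum_{j\in B}X_jv_j$ is a short vector. A short vector chosen from a short list has little correlation with a Gaussian, so the rectangle contributes little.

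The principle that low communication permits shared randomness is due to Impagliazzo, Nisan and Wigderson [24]. Nearly orthogonal Gaussians, analyzed through second derivatives, were used for Boolean pseudorandomness in [25]. In our setting there is a further difficulty: a few large exponents may carry most of the degree. We treat these separately, using the symmetry of $\Sigma$. This is what makes the exponent in the final bound polylogarithmic in $d$.

### 1.2 Organization

Section 2 introduces the models and the tools. Section 3 decomposes a program into separated pairs of variable sets. The main estimate, on Gaussian width, is proved in Section 4. Section 5 derives the generator, and Section 6 gives the algorithm. Section 7 treats further models. Appendix A proves a lemma on Gaussian integration by parts, and Appendix B lists the standard facts we use.

## 2 Preliminaries

Throughout, $n,w,d\ge2$, and $\log$ is to base two. For $A\subseteq[n]=\{1,\dots,n\}$, we write $\bar A$ for its complement, $\mathbf 1_A$ for its indicator vector, and $x_A$ for the variables indexed by $A$. For $z\in\mathbb R^n$, the vector $z_A$ agrees with $z$ on $A$ and is zero elsewhere. The all-ones vector is $\mathbf 1$, and the standard basis vectors are $\mathbf e_j$. For real $t$, put $t^+=\max(t,0)$.

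The *support* of a polynomial $f$ is its set of exponent vectors. For $f\ne0$, the *multiplicity* $\operatorname{mult}_a(f)$ is the least total degree of a monomial in $f(a+x)$. For $u\in\mathbb Z^n$, the *initial form* $\operatorname{in}_u f$ consists of the terms of $f$ whose exponent $\alpha$ minimizes $\langle u,\alpha\rangle$.

### 2.1 Computational Models

**Definition 1.** *An oblivious ABP of width $w$ and degree $d$ consists of a read sequence $i_1,\dots,i_N\in[n]$ and $w\times w$ matrices $P_1,\dots,P_N$. The entries of $P_p$ are polynomials in $\mathbb F[x_{i_p}]$ of degree at most $d$. The program computes the $(1,1)$ entry of $P_1\cdots P_N$. It has read $k$ if every index occurs at most $k$ times in the read sequence.*

This is the matrix form of the model in [12]. The computed polynomial has total degree at most $knd$.

A *general ABP* is a directed acyclic graph with a source and a sink, whose edges are labeled by variables or constants. It computes the sum, over source-to-sink paths, of the products of the labels. The following simulation is well known; see [12].

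**Lemma 1.** *A general ABP with $s$ vertices, in which each variable labels at most $k$ edges, can be simulated by a read-$k$ oblivious ABP of width $s$ and degree one.*

*Proof.* Sort the edges by the topological order of their tails. To an edge $(a,b)$ with label $c$, associate the matrix $I+cE_{ab}$, where $E_{ab}$ is a matrix unit. The edges of every path occur in sorted order. Hence the source-to-sink entry of the product is the polynomial computed. Move this entry to position $(1,1)$ with permutation matrices, and absorb all constant matrices into their neighbors. □

### 2.2 Partial Derivatives Matrix

We use Nisan's matrix [6], treating some of the variables as scalars, as in [12].

**Definition 2.** *Let $A,B\subseteq[n]$ be disjoint, and put $C=[n]\setminus(A\cup B)$. Form the matrix whose $(\alpha,\beta)$ entry is the coefficient of $x_A^\alpha x_B^\beta$ in $f$, an element of $\mathbb F[x_C]$. Its rank over $\mathbb F(x_C)$ is denoted by $\operatorname{rk}_{A,B}(f)$.*

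Equivalently, this is the least number of products of an element of $\mathbb F(x_C)[x_A]$ and an element of $\mathbb F(x_C)[x_B]$ that sum to $f$.

**Lemma 2.** *The quantity $\operatorname{rk}_{A,B}(f)$ does not increase under field extension, under a shift $f(x)\mapsto f(x+a)$, or under passage to an initial form.*

*Proof.* The first two statements follow from the description by sums of products. For the third, let $\tau$ be a new variable, and let $c$ be the minimum of $\langle u,\alpha\rangle$ over the support of $f$. Set
$$\tilde f=\tau^{-c}f(\tau^{u_1}x_1,\dots,\tau^{u_n}x_n).$$
Over $\mathbb F(\tau)$, this substitution preserves the rank. Moreover, $\tilde f$ is a polynomial in $\tau$ and $x$ that equals $\operatorname{in}_uf$ at $\tau=0$. Every vanishing minor still vanishes after setting $\tau=0$. □

### 2.3 Convex Geometry

Let $V\subset\mathbb R^n$ be finite and nonempty. Its *support function* and *Gaussian width* are
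$$H_V(\omega)=\max_{\alpha\in V}\langle\omega,\alpha\rangle,\qquad \operatorname{gw}(V)=\mathbb E\,H_V(\xi),$$
where $\xi$ is a standard Gaussian vector. If $V$ is the support of $g$, we also write $H_g$ and $\operatorname{gw}(g)$. Newton polytopes add under multiplication, so $H_{fg}=H_f+H_g$.

Order vectors $\alpha$ by comparing the tuples $(\langle\omega,\alpha\rangle,\alpha_1,\dots,\alpha_n)$ lexicographically. This total order, denoted by $\prec_\omega$, is compatible with addition. Let $X_V(\omega)$ be the largest element of $V$ in this order. Optimality at two weight vectors gives
$$\langle\omega_1-\omega_2,\;X_V(\omega_1)-X_V(\omega_2)\rangle\ge0. \tag{1}$$

**Lemma 3.** *Over any field, every nonzero polynomial $g$ satisfies $\operatorname{mult}_{\mathbf 1}(g)\le\sqrt{2\pi}\,\operatorname{gw}(g)$.*

*Proof.* We use induction on the number of variables. For a constant, both sides are zero. Write $g=(x_n-1)^cg_1$, where $g_2=g_1|_{x_n=1}$ is nonzero. Then
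$$\operatorname{mult}_{\mathbf 1}(g)=c+\operatorname{mult}_{\mathbf 1}(g_1)\le c+\operatorname{mult}_{\mathbf 1}(g_2).$$
Also, $H_g(\xi)=c\,\xi_n^++H_{g_1}(\xi)$. Put $\xi'=(\xi_1,\dots,\xi_{n-1})$. By convexity,
$$\mathbb E_{\xi_n}H_{g_1}(\xi',\xi_n)\ge H_{g_1}(\xi',0)\ge H_{g_2}(\xi').$$
The last inequality holds because the support of $g_2$ lies in the projection of the support of $g_1$. Since $\mathbb E\,\xi_n^+=1/\sqrt{2\pi}$, we obtain $\operatorname{gw}(g)\ge c/\sqrt{2\pi}+\operatorname{gw}(g_2)$. The induction hypothesis completes the proof. □

The next lemma expresses the symmetry of the second derivatives of $H_V$, and gives a version that survives truncation. It is proved in Appendix A.

**Lemma 4.** *Let $\omega_0,u,u'\in\mathbb R^n$, and let $a,b$ be independent standard Gaussians. Put $X=X_V(\omega_0+au+bu')$.*

1. *We have $\mathbb E[a\langle u',X\rangle]=\mathbb E[b\langle u,X\rangle]$.*
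2. *If $0\le\langle u,\alpha\rangle\le\rho$ for all $\alpha\in V$, then for every real $t$,*
$$\big|\mathbb E\big[a\,(\langle u',X\rangle-t)^+\big]\big|\le\rho\,\mathbb E\big[\,|b|\cdot\mathbb 1\{\langle u',X\rangle>t\}\big].$$

## 3 Decomposing a Read-$k$ Oblivious ABP into Separated Pairs

Our analysis uses the program only through the following property.

**Definition 3.** *A separating system on $[n]$ is a set $\mathcal P$ of pairs $(A,B)$ of disjoint nonempty subsets of $[n]$, such that the rectangles $A\times B$ partition $\{(i,j):i\ne j\}$. Its load is the maximum, over $i$, of the number of pairs with $i\in A\cup B$.*

*A polynomial $f$ is $(\Lambda,R)$-separable if there is such a system, of load at most $\Lambda$, with $\operatorname{rk}_{A,B}(f)\le R$ for all $(A,B)\in\mathcal P$.*

Every separating system has at most $n^2$ pairs and load at most $2n$. By Lemma 2, separability is preserved by field extensions, shifts and initial forms.

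**Lemma 5.** *Let $h=\lceil\log kn\rceil$. Every polynomial computed by a read-$k$ oblivious ABP of width $w$ is $\big(2(3h)^k,\,w^{2k}\big)$-separable. The separating system depends only on the read sequence.*

*Proof.* Append identity matrices so that each variable $x_i$ is assigned a set $T_i$ of exactly $k$ positions. Then append further identity matrices, assigned to no variable, until there are $2^h$ positions. We use the dyadic intervals of positions, any two of which are nested or disjoint.

For $i\ne j$, consider the maximal dyadic intervals that avoid $T_j$. Let $\mathcal I(i,j)$ consist of those that meet $T_i$. These are at most $k$ disjoint intervals covering $T_i$. Call
$$(\mathcal I,\mathcal J)=(\mathcal I(i,j),\mathcal I(j,i))$$
the *type* of $(i,j)$. Every $I\in\mathcal I$ is disjoint from every $J\in\mathcal J$. Indeed, $I$ meets $T_i$ and avoids $T_j$, while $J$ does the opposite, so neither contains the other.

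For a family $\mathcal K$ of intervals, let $A(\mathcal K)$ be the set of indices $i'$ such that $T_{i'}$ is covered by $\mathcal K$ and meets each member of $\mathcal K$. We show that the pairs of type $(\mathcal I,\mathcal J)$ form exactly the rectangle $A(\mathcal I)\times A(\mathcal J)$. They clearly lie in this rectangle.

Conversely, take $i'\in A(\mathcal I)$ and $j'\in A(\mathcal J)$, which are necessarily distinct. Each $I\in\mathcal I$ meets $T_{i'}$ and avoids $T_{j'}$. By maximality, the parent of $I$ meets $T_j$, and hence meets some $J\in\mathcal J$. As $J$ is disjoint from $I$, it is contained in that parent. Thus the parent meets $T_{j'}$, which proves $I\in\mathcal I(i',j')$. Since $\mathcal I$ already covers $T_{i'}$, it follows that $\mathcal I(i',j')=\mathcal I$. The same argument gives $\mathcal I(j',i')=\mathcal J$.

The pairs $(A(\mathcal I),A(\mathcal J))$, one for each type, therefore form a separating system.

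To bound its load, fix $i$ and consider the types with $i\in A(\mathcal I)$. Distinct such types have distinct $\mathcal J$, since their rectangles are disjoint. Each member of $\mathcal J$ is a maximal dyadic interval avoiding $T_i$. There are at most $kh$ such intervals: at most $kh$ non-singleton dyadic intervals meet $T_i$, and each has at most one child that avoids $T_i$. So the number of types under consideration is at most
$$\sum_{s\le k}\binom{kh}{s}\le(3h)^k.$$
The same bound holds for the types with $i\in A(\mathcal J)$.

Finally, put $A=A(\mathcal I)$ and $B=A(\mathcal J)$. Cut the matrix product at the at most $2k$ ends of the intervals in $\mathcal I$, and expand over the matrix indices at the cuts. This gives at most $w^{2k}$ terms. In each term, the factors from inside these intervals contain no variable of $B$, and the other factors contain no variable of $A$. Hence $\operatorname{rk}_{A,B}(f)\le w^{2k}$. □

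The next lemma turns a rank bound into a statement about the Newton polytope.

**Lemma 6.** *Let $g\ne0$ have support $V$, and suppose $\operatorname{rk}_{A,B}(g)\le R$. If $\omega_{\bar A}$ is fixed and $\omega_A$ varies, then $X_V(\omega)_B$ takes at most $R$ values.*

*Proof.* Write $g=\sum_\alpha x_A^\alpha g_\alpha(x_B,x_C)$. The order that $\prec_\omega$ induces on monomials in $x_B,x_C$ is fixed. For every choice of $\omega_A$, the vector $X_V(\omega)_{\bar A}$ is the leading exponent of some $g_\alpha$ in this order.

Suppose the leading exponents of $g_{\alpha_1},\dots,g_{\alpha_s}$ have distinct $B$-parts. Multiplication by a nonzero element of $\mathbb F[x_C]$ does not change the $B$-part of a leading exponent. Thus the largest monomial in a nontrivial $\mathbb F[x_C]$-linear combination of these polynomials cannot cancel. They are therefore independent over $\mathbb F(x_C)$. They are also rows of the matrix in Definition 2, so $s\le R$. □

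## 4 Bounding the Gaussian Width of a Separable Polynomial

Define
$$\theta=\theta(n,\Lambda,R)=2^{24}\,\Lambda^2\,(\ln 2n)^{3/2}\,(\ln 2nR)^{1/2}. \tag{2}$$
We have not tried to optimize the constant or the exponents.

**Theorem 1.** *Let $v_1,\dots,v_n\in\mathbb R^L$ be unit vectors with $0\le\langle v_i,v_j\rangle\le\theta^{-3}$ for $i\ne j$. Let $g$ be a nonzero $(\Lambda,R)$-separable polynomial of total degree at most $m$, over any field. Suppose that $\sum_i\alpha_iv_i$ is the same for all $\alpha$ in the support of $g$. Then $\operatorname{gw}(g)\le m/6$.*

*Proof.* Let $V$ be the support of $g$, and let $\mathcal P$ witness separability. We may assume $\Lambda\le2n$, because lowering $\Lambda$ preserves the hypothesis on the inner products. Put
$$\ell=\ln2n,\qquad\eta=8\sqrt\ell,\qquad\sigma=200\Lambda\eta\ell=1600\Lambda\ell^{3/2}.$$
For $\lambda\in\mathbb R^L$, let $W_A\lambda\in\mathbb R^n$ have $i$th coordinate $\langle v_i,\lambda\rangle$ for $i\in A$, and zero otherwise. For $\pi=(A,B)\in\mathcal P$, write $A_\pi=A$ and $Z_\pi=A\cup B$.

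Choose the following independently:

- standard Gaussian vectors $\xi,\gamma\in\mathbb R^n$;
- a standard Gaussian vector $\lambda_\pi\in\mathbb R^L$ for each $\pi\in\mathcal P$;
- an exponential random variable $\epsilon_\pi$ of mean one for each $\pi\in\mathcal P$.

Define
$$\nu=\gamma+\sum_{\pi\in\mathcal P}\big(W_{A_\pi}\lambda_\pi+\eta\,\epsilon_\pi\mathbf 1_{Z_\pi}\big),\qquad\omega=\sigma\xi+\nu,\qquad X=X_V(\omega).$$

We first check that the perturbation $\nu$ is small compared with $\sigma\xi$. Each coordinate is affected by at most $\Lambda$ pairs. There are at most $n^3$ Gaussians $\langle v_i,\lambda_\pi\rangle$ and at most $n^2$ exponentials. Proposition 2 therefore gives
$$\mathbb E\|\nu\|_\infty\le\sqrt{2\ell}+\Lambda\sqrt{6\ell}+2\Lambda\eta\ell\le4\Lambda\eta\ell=\sigma/50.$$
Every element of $V$ has $\ell_1$-norm at most $m$, so
$$\sigma\langle\xi,X\rangle=H_V(\omega)-\langle\nu,X\rangle\ge\sigma H_V(\xi)-2m\|\nu\|_\infty.$$
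Lemma 4(1), applied to $\xi_j,\gamma_j$ with all other randomness fixed, gives $\mathbb E[\xi_jX_j]=\sigma\,\mathbb E[\gamma_jX_j]$. Hence
$$\operatorname{gw}(g)\le\frac m{25}+\sigma\,\mathbb E\langle\gamma,X\rangle. \tag{3}$$

Next we use the hypothesis that $\sum_iX_iv_i$ is constant. It implies
$$0=\sum_{j}\mathbb E\Big[\gamma_j\Big\langle v_j,\sum_iX_iv_i\Big\rangle\Big]=\mathbb E\langle\gamma,X\rangle+\sum_{\pi\in\mathcal P}E_\pi, \tag{4}$$
where, for $\pi=(A,B)$,
$$E_\pi=\sum_{j\in B}\mathbb E\big[\gamma_j\langle W_Av_j,X\rangle\big].$$
Here we used that the rectangles of $\mathcal P$ partition the off-diagonal positions.

Fix $\pi=(A,B)$ for the moment, and abbreviate $Z=Z_\pi$ and $\lambda=\lambda_\pi$. Split the weight vector as
$$\omega=\omega'+\zeta,\qquad\zeta=W_A\lambda+\gamma_B.$$
The vector $\omega'$ is independent of $(\lambda,\gamma_B)$. The vector $\zeta$ is supported on $Z$, and each of its coordinates there is a standard Gaussian. Call $\zeta$ *good* if $\|\zeta\|_\infty\le\eta$. The probability that it is not good is at most
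$$p:=2n\exp(-\eta^2/2)=(2n)^{-31}.$$
Define
$$M_\pi=\max\big\{\|X_V(\omega'+z)_Z\|_1\;:\;z\text{ is supported on }Z,\ \|z\|_\infty\le\eta\big\}.$$
This is a function of $\omega'$ alone. It is semialgebraic, and hence measurable. We will establish two estimates.

**Claim 1.** $\displaystyle|E_\pi|\le\frac{4\sqrt{\ln2nR}}{\theta}\,\mathbb E M_\pi+3m\sqrt{np}.$

**Claim 2.** $\mathbb E M_\pi\le201\,\mathbb E\|X_{Z_\pi}\|_1.$

These suffice for the theorem. The load bound gives $\sum_\pi\|X_{Z_\pi}\|_1\le\Lambda m$. Combining (3), (4) and the claims,
$$\operatorname{gw}(g)\le\frac m{25}+\frac{804\,\sigma\Lambda\sqrt{\ln2nR}}{\theta}\,m+3\sigma n^2\sqrt{np}\;m.$$
By (2), the second term equals $804\cdot1600\cdot2^{-24}m$, which is at most $m/12$. Since $\sigma\le1600(2n)^2$, the third term is at most $4800(2n)^{-11}m\le m/100$. The total is at most $m/6$.

*Proof of Claim 1.* For $j\in B$, put
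$$a_j=\langle v_j,\lambda\rangle,\qquad u_j=W_Av_j.$$
The standard Gaussian $a_j$ is independent of the component of $\lambda$ orthogonal to $v_j$. If we fix that component and all other randomness except $\gamma_j$, then $\omega$ has the form
$$\omega_0+a_ju_j+\gamma_j\mathbf e_j. \tag{5}$$
Lemma 4(1) thus gives
$$E_\pi=\mathbb E\sum_{j\in B}a_jX_j.$$

For the rest of this proof we condition on $\omega'$. Then $M=M_\pi$ is a constant. Put $t=M/\theta^2$. We split each $X_j$ into its parts below and above $t$.

*The parts below $t$.* Define
$$Y=\mathbb 1\{\|X_B\|_1\le M\}\cdot\sum_{j\in B}\min(X_j,t)\,v_j.$$
The bound on the inner products gives
$$\|Y\|_2^2\le tM+\theta^{-3}M^2\le2M^2/\theta^2.$$
Condition also on $\gamma_B$. This fixes $\omega_{\bar A}$, while $\lambda$ remains a standard Gaussian vector. As $Y$ is a function of $X_B$, Lemma 6 confines it to a fixed list of at most $R$ vectors. Applying Proposition 2 to their inner products with $\lambda$, we obtain
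$$\big|\mathbb E\langle\lambda,Y\rangle\big|\le\sqrt{2\ln2R}\cdot\frac{\sqrt2\,M}{\theta}=\frac{2\sqrt{\ln2R}}{\theta}\,M. \tag{6}$$
The same bound holds after averaging over $\gamma_B$.

*The parts above $t$.* Let
$$V'=\{\alpha\in V:\|\alpha_Z\|_1\le M\},\qquad X'=X_{V'}(\omega).$$
The set $V'$ is nonempty by the definition of $M$. For $j\in B$ and $\alpha\in V'$, we have
$$0\le\langle u_j,\alpha\rangle\le\theta^{-3}M,$$
because $j\notin A$. Apply Lemma 4(2) to $V'$ in the representation (5), and then average over the fixed randomness. This gives
$$\big|\mathbb E\big[a_j(X'_j-t)^+\big]\big|\le\theta^{-3}M\;\mathbb E\big[\,|\gamma_j|\cdot\mathbb 1\{X'_j>t\}\big].$$
Since $\|X'_B\|_1\le M$, at most $\theta^2$ indices $j\in B$ satisfy $X'_j>t$. (If $M=0$, there are none.) Summing over $j$ yields
$$\Big|\mathbb E\sum_{j\in B}a_j(X'_j-t)^+\Big|\le\frac M\theta\,\mathbb E\|\gamma_B\|_\infty\le\frac{\sqrt{2\ell}}{\theta}\,M. \tag{7}$$

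*The remainder.* If $\zeta$ is good, then $X\in V'$, and consequently $X'=X$. In that case
$$\sum_{j\in B}a_jX_j-\langle\lambda,Y\rangle-\sum_{j\in B}a_j(X'_j-t)^+=0.$$
In every case, the left side has absolute value at most $3m\max_{j\in B}|a_j|$. As $\mathbb E\max_ja_j^2\le n$, the Cauchy–Schwarz inequality bounds its expected absolute value by $3m\sqrt{np}$.

Adding this to (6) and (7), and averaging over $\omega'$, proves the claim. □

*Proof of Claim 2.* Let $z$ attain the maximum defining $M_\pi$, and suppose that $\zeta$ is good. Put
$$\alpha=X_V(\omega'+z),\qquad\beta=X_V(\omega+3\eta\mathbf 1_Z).$$
The difference of the two weight vectors is $c=\zeta+3\eta\mathbf 1_Z-z$. It is supported on $Z$, where its coordinates lie in $[\eta,5\eta]$. By (1) and the nonnegativity of exponents,
$$\eta M_\pi\le\langle c,\alpha\rangle\le\langle c,\beta\rangle\le5\eta\|\beta_Z\|_1.$$
The event that $\zeta$ is good is independent of $M_\pi$ and has probability at least $1/2$. Therefore
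$$\mathbb E M_\pi\le10\,\mathbb E\|X_V(\omega+3\eta\mathbf 1_Z)_Z\|_1.$$
Adding $3\eta\mathbf 1_Z$ to $\omega$ is the same as replacing $\epsilon_\pi$ by $\epsilon_\pi+3$. The density of $\epsilon_\pi+3$ is everywhere at most $\exp(3)$ times that of $\epsilon_\pi$. Thus the right side is at most $10\exp(3)\,\mathbb E\|X_Z\|_1$, and $10\exp(3)<201$. □

Both claims are established, and Theorem 1 follows. □

## 5 A Generator for Separable Polynomials

Fix $n,\Lambda,R$ and a degree bound $D\ge1$. Let $b=\lceil\log n\rceil$, and choose a prime
$$q\ge b\,\theta(n,\Lambda,R)^3.$$

We use the polynomial design of Nisan and Wigderson [19]. For $i\in[n]$, let $p_i\in\mathbb F_q[z]$ be the polynomial of degree less than $b$ whose coefficients are the binary digits of $i-1$. Put
$$S_i=\{(z,p_i(z)):z\in\mathbb F_q\}\subseteq\mathbb F_q^2.$$
Each $S_i$ has $q$ elements, and two distinct sets share fewer than $b$ elements. Hence the vectors
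$$v_i=q^{-1/2}\,\mathbf 1_{S_i}\in\mathbb R^{q^2}$$
satisfy the hypothesis on inner products in Theorem 1. The field $\mathbb F_q$ is used only for indexing, and is unrelated to the field of coefficients.

For variables $y=(y_s)_{s\in\mathbb F_q^2}$, define the map $G=(G_1,\dots,G_n)$ by
$$G_i(y)=\prod_{s\in S_i}y_s.$$
Let $r=\lfloor\log D\rfloor+1$. The generator uses $r$ disjoint sets of such variables:
$$\mathcal G\big(y^{(1)},\dots,y^{(r)}\big)=G\big(y^{(1)}\big)+\dots+G\big(y^{(r)}\big). \tag{8}$$

**Lemma 7.** *Let $K$ be any field, and let $f\in K[x_1,\dots,x_n]$ be nonzero and $(\Lambda,R)$-separable. Then, over $K(y)$,*
$$\operatorname{mult}_{G(y)}(f)\le\tfrac12\operatorname{mult}_0(f).$$

*Proof.* For an exponent vector $\alpha$, put $\phi(\alpha)=\sum_i\alpha_i\mathbf 1_{S_i}$. Let $f_\chi$ be the sum of the terms of $f$ with $\phi(\alpha)=\chi$. Then
$$f\big(G_1(y)(1+x_1),\dots,G_n(y)(1+x_n)\big)=\sum_\chi y^\chi f_\chi(\mathbf 1+x).$$
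The left side arises from $f(G(y)+x)$ by scaling the variables by nonzero elements of $K(y)$. On the right side, terms with different $\chi$ cannot cancel. Consequently,
$$\operatorname{mult}_{G(y)}(f)\le\operatorname{mult}_{\mathbf 1}(f_\chi)\qquad\text{whenever }f_\chi\ne0. \tag{9}$$

Put $m=\operatorname{mult}_0(f)$. Take the initial form of $f$ with respect to $\mathbf 1$. Then, for each $s\in\mathbb F_q^2$ in turn, take the initial form with respect to the indicator vector of $\{i:s\in S_i\}$. The result $g$ is nonzero and homogeneous of degree $m$. By Lemma 2, it is $(\Lambda,R)$-separable. All its exponent vectors have the same image $\chi$ under $\phi$.

In fact, $g=f_\chi$. To see this, note that $\|\phi(\alpha)\|_1=q\|\alpha\|_1$. Thus any term of $f$ with $\phi(\alpha)=\chi$ has degree $m$, and survives each of the initial forms taken.

Since $\sum_i\alpha_iv_i=q^{-1/2}\chi$ on the support of $g$, Theorem 1 applies. With Lemma 3, it gives
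$$\operatorname{mult}_{\mathbf 1}(g)\le\sqrt{2\pi}\,\frac m6\le\frac m2.$$
Now use (9). □

**Theorem 2.** *Let $\mathbb F$ be any field, and let $f\in\mathbb F[x_1,\dots,x_n]$ be $(\Lambda,R)$-separable of total degree at most $D$. Then $f=0$ if and only if $f\circ\mathcal G=0$.*

*Proof.* Suppose $f\ne0$. For $0\le s\le r$, consider
$$f_s(x)=f\big(x+G(y^{(1)})+\dots+G(y^{(s)})\big)$$
over the field $\mathbb F(y^{(1)},\dots,y^{(s)})$. Each $f_s$ is nonzero, and is $(\Lambda,R)$-separable by Lemma 2. Lemma 7 gives
$$\operatorname{mult}_0(f_s)\le\tfrac12\operatorname{mult}_0(f_{s-1}).$$
Therefore $\operatorname{mult}_0(f_r)\le D/2^r<1$. The constant term of $f_r$, which is $f\circ\mathcal G$, is thus nonzero. The converse is immediate. □

## 6 A Black-Box PIT Algorithm for Read-$k$ Oblivious ABPs

---

**Algorithm 1.** Identity test for read-$k$ oblivious ABPs.

**Input:** Parameters $n,k,w,d$, and an evaluation oracle for a polynomial $f$ computed by a program with these parameters.

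**Output:** Whether $f$ is zero.

1. Set $\Lambda=2(3\lceil\log kn\rceil)^k$, $R=w^{2k}$, $D=knd$ and $r=\lfloor\log D\rfloor+1$.
2. With $b=\lceil\log n\rceil$ and $\theta$ as in (2), find a prime $q$ such that $b\theta^3\le q=O(b\theta^3)$.
3. Choose a set $U$ of $D+1$ elements of $\mathbb F$, using an extension field if $|\mathbb F|\le D$.
4. Form $\mathcal H=\mathcal G(U^{rq^2})$, with $\mathcal G$ as in (8).
5. Report that $f$ is zero exactly when it vanishes at every point of $\mathcal H$.

---

**Theorem 3.** *Over any field, $\mathcal H$ is a hitting set for all $n$-variate read-$k$ oblivious ABPs of width $w$ and degree $d$, with arbitrary read sequences. Its size, and the number of operations and queries used by Algorithm 1, are at most*
$$\exp\big((\log2kn)^{O(k)}\cdot\log^3w\cdot\log^2d\big).$$
*Queries in an extension field are needed only if $|\mathbb F|\le knd$.*

*Proof.* Let $f\ne0$ be computed by such a program. It has degree at most $D$, and is $(\Lambda,R)$-separable by Lemma 5. Theorem 2 shows that $f\circ\mathcal G\ne0$. Each coordinate of $\mathcal G$ is multilinear, so $f\circ\mathcal G$ has degree at most $D$ in every seed variable. By Proposition 3, it is nonzero somewhere on $U^{rq^2}$.

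For the size, (2) gives
$$q^2=O\big(\Lambda^{12}\log^{11}(2n)\,\log^3(2nR)\big).$$
Hence
$$\log|\mathcal H|\le rq^2\log(D+1)=O\big(\Lambda^{12}\log^{11}(2n)\,\log^3(2nR)\,\log^2D\big).$$
Substituting the values from Step 1 yields the stated bound.

A suitable prime exists by Bertrand's postulate. It can be found by trial division, starting from an integer upper estimate for $b\theta^3$ that is correct up to a constant factor. Each point of $\mathcal H$ takes $O(nrq)$ field operations to compute. If $|\mathbb F|\le D$, there is an extension with more than $D$ and at most $D^2$ elements, and exhaustive search constructs it in time polynomial in $D$. These costs are all within the stated bound. □

In characteristic zero we may take $U=\{0,\dots,D\}$. The points then have integer coordinates of $O(q\log D)$ bits.

For polynomial width and degree, the bound is quasi-polynomial when $k$ is constant, and is $2^{n^{o(1)}}$ when $k=o(\log n/\log\log n)$. The width lower bound of [12] also ceases to be informative when $k$ reaches a sufficiently large multiple of $\log n/\log\log n$.

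## 7 Consequences for Other Models

### 7.1 General ABPs and Formulas of Bounded Read

**Corollary 1.** *Over any field, general ABPs with at most $s$ vertices, in which each variable labels at most $k$ edges, have an explicit hitting set of size*
$$\exp\big((\log2kn)^{O(k)}\log^3s\big).$$
*The same holds for formulas with at most $s$ leaves in which each variable labels at most $k$ leaves. An extension field is used as in Theorem 3.*

*Proof.* The first statement follows from Lemma 1 and Theorem 3. For the second, use series composition for products and parallel composition for sums [26]. This converts the formula to a general ABP with at most $s+1$ vertices and one edge per leaf. □

The restriction here counts occurrences in the whole program. We make no claim about programs that bound only the number of occurrences along each path.

### 7.2 Limits of Read-$k$ Oblivious ABPs

**Corollary 2.** *Let $\mathbb F$ be algebraically closed. The set $\mathcal H$ hits every nonzero polynomial in the Zariski closure of the class in Theorem 3, taken in the space of polynomials of degree at most $knd$.*

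*Proof.* There are finitely many read sequences, so it suffices to treat the closure for one sequence. Lemma 5 supplies a single separating system for all programs with that sequence. Each condition $\operatorname{rk}_{A,B}(f)\le R$ says that certain minors vanish identically in $x_C$. These are polynomial conditions on the coefficients of $f$. Every polynomial in the closure is therefore $(\Lambda,R)$-separable, and the proof of Theorem 3 applies. □

## A Proof of Lemma 4

Regard $X$ as a function of $(a,b)$, and put
$$\Phi(a,b)=H_V(\omega_0+au+bu'),\qquad\psi(a,b)=\langle u',X\rangle.$$
For fixed $a$, the function $\Phi(a,\cdot)$ is convex and piecewise linear, and $\psi(a,b)$ is a subgradient at $b$. Thus $\psi(a,\cdot)$ is nondecreasing, and equals $\partial_b\Phi$ except at finitely many points. In the same way, for fixed $b$ we have $\partial_a\Phi=\langle u,X\rangle$ except at finitely many points. These statements hold regardless of how ties are broken.

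Applying Proposition 1 in either variable gives
$$\mathbb E[a\langle u',X\rangle]=\mathbb E[ab\,\Phi(a,b)]=\mathbb E[b\langle u,X\rangle].$$
This proves the first part.

For the second part, suppose first that $\langle u',\alpha\rangle>t$ for all $\alpha\in V$. Then the first part gives
$$\big|\mathbb E[a(\psi-t)^+]\big|=\big|\mathbb E[a\psi]\big|=\big|\mathbb E[b\langle u,X\rangle]\big|\le\rho\,\mathbb E|b|,$$
which is the required bound.

Otherwise, for every $a$ we have $\psi(a,b)\le t$ when $b$ is sufficiently negative. We may then define the finite, nonnegative function
$$Q(a,b)=\int_{-\infty}^b(\psi(a,s)-t)^+\,ds.$$
It is Lipschitz in $b$, uniformly in $a$. Since $\psi(a,\cdot)$ is nondecreasing,
$$Q(a,b)=\sup_{s\le b}\big[\Phi(a,b)-\Phi(a,s)-t(b-s)\big].$$

The hypothesis on $u$ makes $\Phi$ nondecreasing and $\rho$-Lipschitz in $a$. The difference of two such functions is $\rho$-Lipschitz. Hence each bracketed expression is $\rho$-Lipschitz in $a$, and so is $Q$.

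Wherever $\psi(a,b)\le t$, monotonicity gives $Q(a,b)=0$. Such a point is a minimum of $Q$, so $\partial_aQ$ is zero there if it exists. It follows that, for every $b$ and almost every $a$,
$$|\partial_aQ(a,b)|\le\rho\cdot\mathbb 1\{\psi(a,b)>t\}.$$
Two more applications of Proposition 1 give
$$\mathbb E[a(\psi-t)^+]=\mathbb E[ab\,Q(a,b)]=\mathbb E[b\,\partial_aQ(a,b)].$$
Taking absolute values proves the second part. □

## B Standard Facts

The first proposition is ordinary integration by parts against the Gaussian density. For the Gaussian bounds in the second, see [27].

**Proposition 1.** *If $a$ is a standard Gaussian and $F:\mathbb R\to\mathbb R$ is Lipschitz, then $\mathbb E[aF(a)]=\mathbb E[F'(a)]$.*

**Proposition 2.** *A standard Gaussian $a$ satisfies $\Pr[|a|>t]\le2\exp(-t^2/2)$ for $t\ge0$. If $a_1,\dots,a_N$ are centered Gaussians of variance at most $s^2$, not necessarily independent, then*
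$$\mathbb E\max_i|a_i|\le s\sqrt{2\ln2N}.$$
*The maximum of $N$ independent exponential variables of mean one has expectation $\sum_{i=1}^N1/i\le1+\ln N$.*

**Proposition 3** ([28, Lemma 2.1]). *Let $F$ be a nonzero polynomial in $N$ variables over a field, of degree at most $D$ in each variable. If $U$ is a set of more than $D$ field elements, then $F$ is nonzero at some point of $U^N$.*
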